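\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\HH}{\mathrm{HH}}
\newcommand{\Hh}{\mathrm{H}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Nm}{\mathsf{N}}
\newcommand{\Ae}{A^{\mathrm{e}}}
\newcommand{\us}{\overline{s}}
\newcommand{\ls}{\underline{s}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}

\numberwithin{equation}{section}
\newtheorem{defi}{Definition}[section]
\newtheorem{theo}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{cor}[defi]{Corollary}
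\newtheorem*{main}{Main result}
\theoremstyle{remark}
\newtheorem{rem}[defi]{Remark}

\title[Hochschild (co)homology and Serre dimensions]
{A bound on the Hochschild (co)homology of a smooth and proper dg algebra by its Serre dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We bound the degrees in which the Hochschild homology and cohomology of a smooth and proper dg algebra can be nonzero in terms of its Serre dimensions, over any field of characteristic zero. This answers a question of Kuznetsov and Perry. We also prove that the negative Hochschild cohomology of a smooth and proper fractional Calabi--Yau category vanishes and that its zeroth Hochschild cohomology is reduced.
\end{abstract}

\section*{Introduction}

In 1962, Hochschild, Kostant and Rosenberg \cite{HKR} identified the Hochschild homology of a smooth commutative algebra with its differential forms. For a smooth projective variety $X$ in characteristic zero, their theorem has three consequences: $\HH_j(X)$ vanishes for $|j|>\dim X$, the Hochschild cohomology lies in degrees $0$ to $2\dim X$, and $\HH^0(X)$ is a product of fields. The noncommutative counterparts of such varieties are the smooth and proper dg algebras. They have no differential forms, and one must first decide what their dimension is.

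In 1989, Bondal and Kapranov \cite{BK} introduced the \emph{Serre functor} $S$. Building on \cite{DHKK}, Elagin and Lunts \cite{EL} later defined the \emph{upper} and \emph{lower Serre dimensions} $\us$ and $\ls$, which measure how fast the powers of $S$ shift cohomology. Both are equal to $\dim X$ for a variety. Both are equal to $m/\ell$ for a fractional Calabi--Yau category, that is, when $S^\ell\cong[m]$.

In 2021, Kuznetsov and Perry \cite{KP} computed the Serre dimensions of the residual categories of Fano complete intersections. They noticed that in these examples the \emph{Hochschild level} $\max\{j\mid \HH_j\neq0\}$ is at most $\us$, and they asked whether this holds for every smooth and proper category \cite[Remark 1.8]{KP}. The question is not formal even for a Calabi--Yau category, where it amounts to the vanishing of negative Hochschild cohomology. Conditions of this kind on Calabi--Yau categories are usually imposed as hypotheses, under the name of \emph{connectedness} (cf.\ \cite{Kuz,Perry}).

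Our approach has a parallel in the theory of Frobenius algebras, whose Serre functor is the twist by the Nakayama automorphism $\nu$. Following Kowalzig and Kr\"ahmer \cite{KK}, Lambre, Zhou and Zimmermann \cite{LZZ} studied Hochschild cohomology through Hochschild chains twisted by $\nu$. Itagaki, Sanada and Usui \cite{ISU} extended this to complete cohomology. The twisted chains carry a cyclic operator, and for diagonalizable $\nu$ it forces every eigenspace of the complete complex to be acyclic except the fixed one. They used this to construct a Batalin--Vilkovisky structure.

Here we twist the chains by the $p$-th power of a bimodule, such as the Serre bimodule, and let a cyclic group rotate the $p$ factors. In the complete cohomology of this group, again only the fixed part survives. This leads to the following extension of the three facts above.

\begin{main}
Let $A$ be a nonzero smooth and proper dg algebra over a field of characteristic zero, with Serre dimensions $\ls\le\us$.
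\begin{enumerate}
\item $\HH_j(A)=0$ for $|j|>\us$. Thus the question of Kuznetsov and Perry has an affirmative answer in characteristic zero.
\item $\HH^j(A)=0$ unless $\ls-\us\le j\le 2\us$.
\item If $\us-\ls<1$, for instance if $A$ is fractional Calabi--Yau, then $\HH^j(A)=0$ for $j<0$, and $\HH^0(A)$ is a finite product of fields.
\end{enumerate}
(See Corollary \ref{cor:bounds} and Theorem \ref{thm:centre}.)
\end{main}

The first two statements are special cases of a bound for arbitrary perfect coefficients (Theorem \ref{thm:range}). We do not treat fields of positive characteristic.

The comparison between a bimodule and its $p$-th power has a long history. It is a version with coefficients of Kaledin's noncommutative Cartier isomorphism \cite{Kal}, and was studied for $p=2$ by Lipshitz and Treumann \cite{LT}. The underlying map of spectra goes back to Lindenstrauss and McCarthy \cite{LM}; see \cite{Law,KMN} for treatments based on \cite{NS}. That a lift to the sphere spectrum simplifies such comparisons is explained by Mathew \cite{Mat}. Deducing a vanishing theorem from the behaviour of high $p$-th powers is the idea of Raynaud's proof of Kodaira vanishing in \cite{DI}. Equivariant $p$-th powers of Hochschild classes also occur in Chen's work on $p$-curvature \cite{Chen}. The steps we add are Propositions \ref{prop:slope} and \ref{prop:weight} and their application to the Serre bimodule.

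The sections are arranged as follows. Section \ref{sec:prelim} collects facts on dg algebras and Serre dimensions. In Section \ref{sec:cyclic} we compute the complete cohomology of a cyclic tensor power. Section \ref{sec:reduction} passes from characteristic zero to large primes, with estimates that are uniform in the prime. Section \ref{sec:bounds} contains the main theorems and their proofs, and Section \ref{sec:examples} discusses three classes of examples.

\section{Preliminaries}\label{sec:prelim}

Complexes are graded cohomologically and all tensor products are derived. For a complex $X$, we write $\inf X$ and $\sup X$ for the least and the greatest degree of its cohomology, with $\inf 0=+\infty$ and $\sup 0=-\infty$. We identify dg algebras over a commutative ring with $\mathbb{E}_1$-algebras over its Eilenberg--MacLane spectrum \cite[Section 7.1.4]{HA}. The sphere spectrum is denoted by $\Sph$.

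\subsection{Smooth and proper algebras and Hochschild (co)homology}

Let $\Lambda$ be a commutative ring or an $\mathbb{E}_\infty$-ring, and let $A$ be a $\Lambda$-algebra. A \emph{bimodule} is a module over $\Ae=A\otimes_\Lambda A^{\mathrm{op}}$. The algebra $A$ is \emph{smooth} if it is perfect over $\Ae$, and \emph{proper} if it is perfect over $\Lambda$. For a bimodule $M$, let $M^n$ be its $n$-th tensor power over $A$, and put
\[
C(M)=C(A,M)=M\otimes_{\Ae}A .
\]
This is the realization of the cyclic bar construction $[i]\mapsto M\otimes_\Lambda A^{\otimes i}$. If $A$ is smooth and proper, a bimodule is perfect if and only if it is perfect over $\Lambda$. For such $M$, the objects $M^n$ and $C(M)$ are perfect over $\Lambda$. These constructions commute with base change, which we indicate by a subscript.

Now let $A\neq0$ be smooth and proper over a field $k$, and let $D=\Hom_k(-,k)$. We put $\Hh_j(A,M)=\Hh^{-j}C(M)$ and $\HH_j(A)=\Hh_j(A,A)$, and we let $\HH^j(A)$ be the $j$-th cohomology of $\RHom_{\Ae}(A,A)$. Consider the bimodules
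\[
\omega=D(A),\qquad A^\vee=\RHom_{\Ae}(A,\Ae).
\]
They are perfect and mutually inverse under $\otimes_A$, and $S=-\otimes_A\omega$ is the Serre functor of the category $\per A$ of perfect right modules \cite{Shk}. Biduality for the perfect bimodule $A$ and the tensor-Hom adjunction give isomorphisms
\begin{equation}\label{eq:rep}
\RHom_{\Ae}(A^\vee,M)\simeq C(M),\qquad \RHom_{\Ae}(M,\omega)\simeq DC(M),
\end{equation}
both natural in $M$. Taking $M=A^\vee$ in the first, we get
\begin{equation}\label{eq:coh}
\HH^j(A)\cong \Hh_{-j}(A,A^\vee).
\end{equation}

\begin{lem}\label{lem:detect}
If $f$ is a nonzero morphism $A^\vee\to M$ or $M\to\omega$ in the derived category of bimodules, then $C(f)\neq0$.
\end{lem}

\begin{proof}
We use the naturality of \eqref{eq:rep}. In the first case $C(f)$ sends the class of $\id_{A^\vee}$ to the class of $f$. In the second case $DC(f)$ sends the class of $\id_\omega$ to the class of $f$.
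\end{proof}

\subsection{Serre dimensions}

\begin{lem}\label{lem:c}
Let $A$ be a smooth and proper algebra over a commutative ring $R$. There is an integer $c\ge0$ such that, for every field $\kappa$ over $R$ and all perfect $A_\kappa$-bimodules $X$ and $Y$,
\begin{align*}
\sup (X\otimes_{A_\kappa}Y)&\le \sup X+\sup Y+c, & \sup C(X)&\le\sup X+c,\\
\inf (X\otimes_{A_\kappa}Y)&\ge \inf X+\inf Y-c, & \inf C(X)&\ge\inf X-c.
\end{align*}
\end{lem}

\begin{proof}
For some $c$, the bimodule $A$ is a retract of a finite iterated extension of bimodules $\Ae[i]$ with $|i|\le c$. This remains true over $\kappa$. Hence $X\otimes_{A_\kappa}A_\kappa\otimes_{A_\kappa}Y$ is obtained in the same way from the complexes $X\otimes_\kappa Y[i]$, and $C(X)$ from the complexes $X[i]$.
\end{proof}

Let $A\ne0$ again be smooth and proper over a field, and let $M$ be a perfect bimodule. By Lemma \ref{lem:c}, the sequence $\sup M^n+c$ is subadditive and the sequence $\inf M^n-c$ is superadditive. So the following limits exist.

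\begin{defi}[cf.\ \cite{EL,FF}]
The \emph{shifting numbers} of $M$ are
\[
\tau^-(M)=-\lim_{n\to\infty}\frac{\sup M^n}{n}\in(-\infty,+\infty],\qquad
\tau^+(M)=-\lim_{n\to\infty}\frac{\inf M^n}{n}\in[-\infty,+\infty).
\]
The \emph{lower} and \emph{upper Serre dimensions} of $A$ are $\ls=\tau^-(\omega)$ and $\us=\tau^+(\omega)$.
\end{defi}

The Serre dimensions are those of $\per A$ in the sense of \cite[Definition 5.3]{EL}. Since $\omega^n\neq0$ for all $n$, they are finite and $\ls\le\us$. Clearly $\tau^\pm(A)=0$ and $\tau^\pm(M[i])=\tau^\pm(M)+i$. Serre duality gives $\Hh^i((A^\vee)^n)\cong D\Hh^{-i}(\omega^{n+1})$, whence
\begin{equation}\label{eq:inverse}
\tau^-(A^\vee)=-\us,\qquad \tau^+(A^\vee)=-\ls .
\end{equation}

\subsection{Rings of definition}

For ordinary rings the next lemma is due to To\"en \cite{Toen}. We repeat his argument because we also need it for $\Q=\operatorname{colim}_n\Sph[1/n]$.

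\begin{lem}\label{lem:descent}
Let a field $k$ be the colimit of a filtered system of $\mathbb{E}_\infty$-rings $\Lambda_i$. Every smooth and proper $k$-algebra $A$ is the base change of a smooth and proper $\Lambda_i$-algebra for some $i$. Any finite collection of perfect bimodules, morphisms between them, and homotopies between morphisms descends after $i$ is increased.
\end{lem}

\begin{proof}
The last assertion is the standard compatibility of perfect modules with filtered colimits of rings.

A smooth and proper dg algebra is a compact object in the $\infty$-category of $k$-algebras \cite[Corollary 2.13]{TV}. So $A$ is a retract of an algebra with finitely many cells. The cells descend. So does the retract, because a filtered colimit of idempotent complete $\infty$-categories is idempotent complete \cite[Section 4.4.5]{HTT}. Thus $A\simeq B_k$ for a compact $\Lambda_i$-algebra $B$. The fibre of $B^{\mathrm e}\to B$ is the cotangent complex of $B$ \cite[Section 7.3.5]{HA}, which is a compact bimodule. Hence $B$ is smooth.

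Choose a finite sum $P$ of shifts of $\Lambda_i$ with $P_k\simeq A$. The regular module gives an algebra map $B\to\End_k(P_k)$. By compactness it factors through $\End_{\Lambda_i}(P)$ after $i$ is increased. Then $P$ is a $B$-module, and it is perfect over $B$ because $B$ is smooth and $P$ is perfect over $\Lambda_i$. The perfect $B$-modules $P$ and $B$ become equivalent over $k$, hence over some $\Lambda_j$. So $B_{\Lambda_j}$ is proper.
\end{proof}

\section{Cyclic tensor powers and complete cohomology}\label{sec:cyclic}

Let $p$ be a prime, and let $G$ be a cyclic group of order $p$ with generator $g$. For an $\mathbb{E}_\infty$-ring $\Lambda$, let $\Mod_\Lambda^{BG}$ be the $\infty$-category of $\Lambda$-modules with $G$-action. There is a symmetric monoidal functor
\[
\Nm:\Mod_\Lambda\to\Mod_\Lambda^{BG},\qquad \Nm X=X^{\otimes_\Lambda p},
\]
where $G$ rotates the factors. Since $G$ is abelian, $g$ defines a symmetric monoidal automorphism $t$ of the identity functor of $\Mod_\Lambda^{BG}$. In particular, $t$ is an automorphism of every algebra $B$ in this category. For a $B$-bimodule $Y$, let $Y_t$ denote $Y$ with its right action twisted by $t$.

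\begin{defi}
The \emph{cyclic tensor power} of a bimodule $M$ over a $\Lambda$-algebra $A$ is
\[
C^{(p)}(M)=C^{(p)}(A,M)=C\bigl(\Nm A,(\Nm M)_t\bigr)\in\Mod_\Lambda^{BG}.
\]
\end{defi}

The cyclic bar construction on the right is the diagonal of the $p$-fold simplicial object with terms $M\otimes A^{\otimes i_1}\otimes\cdots\otimes M\otimes A^{\otimes i_p}$. Realizing one direction at a time, we find that
\begin{equation}\label{eq:underlying}
C^{(p)}(M)\simeq C(M^p)\quad\text{as $\Lambda$-modules.}
\end{equation}
The construction commutes with base change. For $\Lambda=\Fp$ it is an object of the derived category $\mathcal D(\Fp G)$. It is then represented by the ordinary Hochschild complex of the dg algebra $A^{\otimes p}$ with coefficients in $(M^{\otimes p})_t$.

\begin{rem}
Let $\sigma$ be an automorphism of $A$ and let $M=A_\sigma$. Then $M^p=A_{\sigma^p}$, and $g$ acts on $\Hh_*(A,A_{\sigma^p})$ as $\sigma^{\pm1}$ does. The relation $g^p=1$ thus expresses that an automorphism acts trivially on the homology which it twists. This is the fact obtained from the twisted Connes operator in \cite{KK,LZZ,ISU}. In characteristic $p$ the operator $g$ has no eigenvalue other than $1$, and the Tate construction will replace the projection onto the fixed eigenspace.
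\end{rem}

Let $(-)^{tG}:\Sp^{BG}\to\Sp$ be the Tate construction. For a bounded complex of $\Fp G$-modules, its homotopy groups are the complete cohomology groups over the Frobenius algebra $\Fp G$. In particular $\Fp^{tG}\neq0$. We use two results of Nikolaus and Scholze.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item The functor $(-)^{tG}$ is exact and lax symmetric monoidal, and it vanishes on induced objects. The map $(-)^{hG}\to(-)^{tG}$ is initial among lax symmetric monoidal transformations from $(-)^{hG}$ to functors with these properties \cite[Theorem I.3.1 and its proof]{NS}.
\item There is a lax symmetric monoidal transformation $\Delta:X\to(\Nm X)^{tG}$ of functors on $\Sp$, the \emph{Tate diagonal} \cite[Section III.3]{NS}.
\end{enumerate}

The following proposition is a form of the comparison studied in \cite{LT,Law,KMN}. We give a proof of the version we need. In it, $\otimes$ is taken over $\Sph$; on $\Sph[1/n]$-modules this agrees with the tensor product over $\Sph[1/n]$.

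\begin{prop}\label{prop:tate}
Let $\bA$ be a proper $\Sph[1/n]$-algebra, and let $p$ be a prime not dividing $n$. For perfect $\bA$-bimodules $\bM$ there is an equivalence, natural in $\bM$,
\[
\Fp^{tG}\otimes C(\bA,\bM)\simeq C^{(p)}(\bA_{\Fp},\bM_{\Fp})^{tG}.
\]
\end{prop}

\begin{proof}
\emph{Construction of the map.} The automorphism $t$ is the identity on spectra with trivial action. Passing to right adjoints, we see that it induces the identity of the lax symmetric monoidal functor $(-)^{hG}$, up to homotopy. By the universal property in (i), the same holds for $(-)^{tG}$. Fix such a homotopy, and put $B=\Nm\bA$. The homotopy gives an equivalence of $B^{tG}$-bimodules
\[
(\Nm\bM)^{tG}\simeq((\Nm\bM)_t)^{tG},
\]
which is natural in $\bM$ and is the identity on underlying spectra. Using (ii) and then the lax monoidal structure of $(-)^{tG}$, we obtain
\[
\varphi:C(\bA,\bM)\to C\bigl(B^{tG},((\Nm\bM)_t)^{tG}\bigr)\to C^{(p)}(\bA,\bM)^{tG}.
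\]
On $0$-simplices, $\varphi$ is the Tate diagonal of $\bM$. Multiplication by $\Fp^{tG}$ now gives a natural map
\[
\Phi_{\bM}:\Fp^{tG}\otimes C(\bA,\bM)\to\bigl(\Fp\otimes C^{(p)}(\bA,\bM)\bigr)^{tG}=C^{(p)}(\bA_{\Fp},\bM_{\Fp})^{tG}.
\]

\emph{Exactness.} The source of $\Phi$ is exact in $\bM$. For the target, let $\bM'\to\bM\to\bM''$ be a cofibre sequence. Then $\Nm\bM$ has a finite equivariant filtration by $B$-bimodules. Its $i$-th quotient, for $0\le i\le p$, is the sum over the $i$-element subsets $I\subset G$ of the tensor products having $\bM''$ in the positions $I$ and $\bM'$ elsewhere. The extreme quotients are $\Nm\bM'$ and $\Nm\bM''$. For $0<i<p$, the group $G$ permutes these subsets freely, so the quotient is induced. It stays induced under $\Fp\otimes C(B,(-)_t)$, and is then annihilated by $(-)^{tG}$. Hence the target is exact. The same argument shows that $X\mapsto(\Fp\otimes\Nm X)^{tG}$ is an exact functor of spectra.

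\emph{The free bimodule.} By exactness it suffices to treat $\bM=\bA\otimes\bA$. Compose the map $\id\otimes1:\bA\to\bA\otimes\bA$, or its $p$-th tensor power, with the inclusion of $0$-simplices. This gives equivalences
\[
\bA\simeq C(\bA,\bA\otimes\bA),\qquad B\simeq C(B,(B\otimes B)_t).
\]
By the naturality of $\Delta$, they identify $\varphi$ with $\Delta:\bA\to(\Nm\bA)^{tG}$. So $\Phi_{\bM}$ is the case $X=\bA$ of the natural map
\[
\Fp^{tG}\otimes X\to(\Fp\otimes\Nm X)^{tG}.
\]
This map is an equivalence for $X=\Sph$, because $\Delta$ is unital. Both sides turn $\Sph\to\Sph[1/n]$ into an equivalence, because $p\nmid n$. By exactness the map is an equivalence for every perfect $\Sph[1/n]$-module $X$, and in particular for $X=\bA$.
\end{proof}

\section{Reduction modulo large primes}\label{sec:reduction}

We shall take the $p$-th power of a bimodule modulo the same prime $p$. We therefore need estimates that hold for all exponents and all large primes at once.

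\begin{lem}\label{lem:uniform}
Let $R$ be a noetherian subring of a field $k$, let $A$ be a smooth and proper $R$-algebra, and let $f:M\to N$ be a morphism of perfect bimodules. Let $\alpha<\tau^-(M_k)$ and $\beta>\tau^+(N_k)$ be real numbers. There are a nonzero $r\in R$ and a constant $b$ such that the following hold for every field $\kappa$ over $R[1/r]$.
\begin{enumerate}
\item For all $i\ge1$, the numbers $\sup M_\kappa^i$ and $\sup C(M_\kappa^i)$ are at most $-\alpha i+b$, and the numbers $\inf N_\kappa^i$ and $\inf C(N_\kappa^i)$ are at least $-\beta i-b$.
\item If $C(f_k)\ne0$, then $C(f_\kappa)\ne0$.
\item $\dim_\kappa\HH^j(A_\kappa)=\dim_k\HH^j(A_k)$ for all $j$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $c$ from Lemma \ref{lem:c}, and choose $e\ge1$ with
\[
\sup M_k^e+c\le-\alpha e,\qquad \inf N_k^e-c\ge-\beta e .
\]
Consider the following finitely many perfect complexes over $R$: the $M^i$ and $N^i$ for $1\le i\le e$, the complexes $C(M)$ and $C(N)$, the cone of $C(f)$, and $\RHom_{\Ae}(A,A)$. By generic freeness, they all become sums of shifts of $R[1/r]$ after a suitable $r\neq0$ is inverted. Their Betti numbers over $\kappa$ are then the same as over $k$. This gives (3). It also gives (2), because the rank of $C(f_\kappa)$ on cohomology is determined by the Betti numbers of its source, its target and its cone.

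For (1), write $i=qe+i_0$ with $1\le i_0\le e$. By Lemma \ref{lem:c},
\[
\sup M_\kappa^i\le q(\sup M_k^e+c)+\sup M_k^{i_0}\le-\alpha i+\bigl(\alpha i_0+\sup M_k^{i_0}\bigr).
\]
The last term is bounded above independently of $i$ and $\kappa$. The estimate for $N$ is symmetric, and applying $C$ costs at most $c$.
\end{proof}

For a morphism $f:M\to N$ of bimodules over a smooth and proper algebra $A$ over a field, we shall also keep track of the following condition:
\begin{equation}\tag{$*$}\label{eq:star}
M=N=\omega,\qquad f\circ f=0,\qquad \HH^j(A)=0\ \text{ for } j<0 .
\end{equation}

\begin{prop}\label{prop:reduction}
Let $A$ be a smooth and proper dg algebra over a field $k$ of characteristic zero, and let $f:M\to N$ be a morphism of perfect bimodules with $C(f)\ne0$. Let $\alpha<\tau^-(M)$ and $\beta>\tau^+(N)$ be real numbers. Then there is a constant $b$ with the following property. For every sufficiently large prime $p$, there are a smooth and proper dg $\Fp$-algebra $A_p$ and a morphism $f_p:M_p\to N_p$ of perfect $A_p$-bimodules such that:
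\begin{enumerate}
\item $\sup C^{(p)}(M_p)\le-\alpha p+b$ and $\inf C^{(p)}(N_p)\ge-\beta p-b$;
\item $C^{(p)}(f_p)$ is nonzero in $\mathcal D(\Fp G)$;
\item if $f$ satisfies \eqref{eq:star}, then so does $f_p$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Reduction to $k=\Q$.} By Lemma \ref{lem:descent}, the algebra $A$ and the morphism $f$ descend to a finitely generated $\Q$-subalgebra $R\subset k$. Under \eqref{eq:star}, we take $M_R=N_R=\RHom_R(A_R,R)$ and enlarge $R$ so that $f_R\circ f_R=0$. Choose $\alpha'$ and $\beta'$ with $\alpha<\alpha'<\tau^-(M)$ and $\beta>\beta'>\tau^+(N)$, and apply Lemma \ref{lem:uniform} to them. Let $K$ be the residue field of a maximal ideal of $R[1/r]$. It is a number field, and
\[
\tau^-(M_K)\ge\alpha'>\alpha,\qquad \tau^+(N_K)\le\beta'<\beta,\qquad C(f_K)\ne0 .
\]
Condition \eqref{eq:star} is preserved. So we may assume that $k=K$.

Since $K$ is a direct factor of the ring $K\otimes_\Q K$, the algebra $A\otimes_KA^{\mathrm{op}}$ is a direct factor of $A\otimes_\Q A^{\mathrm{op}}$. Hence $A$ is smooth and proper over $\Q$. Restriction of scalars does not change tensor powers, the functor $C$, or Hochschild cohomology. The trace of $K/\Q$ identifies $\Hom_K(A,K)$ with $\Hom_\Q(A,\Q)$. So we may assume that $k=\Q$.

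\emph{Lifting to the sphere.} By Lemma \ref{lem:descent}, there are an integer $n$, a smooth and proper $\Sph[1/n]$-algebra $\bA$, and a morphism $\mathbf f:\bM\to\bN$ of perfect bimodules whose base changes to $\Q$ are $A$ and $f$. Under \eqref{eq:star}, we take $\bM=\bN$ to be the $\Sph[1/n]$-linear dual of $\bA$, and we enlarge $n$ so that $\mathbf f\circ\mathbf f$ is null.

Since $C(f)\ne0$, the identity of some shift $\Q[j]$ factors through $C(f)$. The modules $C(\bM)$ and $C(\bN)$ are perfect. So, after enlarging $n$ again, the identity of $\Sph[1/n][j]$ factors through $C(\mathbf f)$.

\emph{Reduction modulo $p$.} For $p\nmid n$, let $A_p$ and $f_p$ be the base changes of $\bA$ and $\mathbf f$ to $\Fp$. Apply Lemma \ref{lem:uniform} to their base changes to $R=\mathbb Z[1/n]\subset\Q$. Together with \eqref{eq:underlying}, it gives (1) and (3) for all but finitely many $p$. The identity of the nonzero spectrum $\Fp^{tG}[j]$ factors through $\Fp^{tG}\otimes C(\mathbf f)$. By Proposition \ref{prop:tate}, the map $C^{(p)}(f_p)^{tG}$ is therefore nonzero. This proves (2).
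\end{proof}

\section{Bounds on the Hochschild (co)homology}\label{sec:bounds}

The question of Kuznetsov and Perry arose from the following computation.

\begin{theo}[{\cite[Theorem 1.7 and Remark 1.8]{KP}}]\label{thm:KP}
Let $X$ be a smooth Fano complete intersection of index $\iota$ in characteristic zero, defined by equations of degrees greater than $1$, the largest of which is $e$. Let $\mathcal R_X$ be the right orthogonal of $\mathcal O_X,\dots,\mathcal O_X(\iota-1)$ in $\mathcal D^b(X)$. Then $\mathcal R_X$ has upper Serre dimension $\dim X-2\iota/e$. Unless $X$ is a quadric of odd dimension, its Hochschild level is $\dim X-2\lceil\iota/e\rceil$.
\end{theo}

For the remainder of this section, $A$ is a nonzero smooth and proper dg algebra over a field $k$ of characteristic zero. We prove the following two theorems.

\begin{theo}\label{thm:range}
Let $M$ be a perfect $A$-bimodule. If $\Hh_j(A,M)\ne0$, then
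\[
\tau^-(M)-\us\le j\le\tau^+(M)+\us .
\]
\end{theo}

Taking $M=A$ and $M=A^\vee$, and using \eqref{eq:coh} and \eqref{eq:inverse}, we obtain the first two parts of the main result.

\begin{cor}\label{cor:bounds}
We have $\HH_j(A)=0$ for $|j|>\us$, and $\HH^j(A)=0$ unless $\ls-\us\le j\le2\us$.
\end{cor}

\begin{theo}\label{thm:centre}
If $\us-\ls<1$, then $\HH^j(A)=0$ for $j<0$, and $\HH^0(A)$ is a finite product of fields.
\end{theo}

We call $\per A$ \emph{indecomposable} if it is not the direct sum of two nonzero triangulated subcategories.

\begin{cor}\label{cor:CY}
Suppose that $k$ is algebraically closed, that $\per A$ is indecomposable, and that $\us-\ls<1$. Then $\HH^0(A)=k$. If moreover $\omega\simeq A[d]$ as bimodules, then $\HH_j(A)=0$ for $|j|>d$, and $\HH_d(A)$ and $\HH_{-d}(A)$ have dimension one.
\end{cor}

\begin{proof}
An idempotent of $\HH^0(A)$ other than $0$ and $1$ would split the identity functor into two nonzero summands, and so would decompose $\per A$. Hence $\HH^0(A)=k$ by Theorem \ref{thm:centre}. If $\omega\simeq A[d]$, then $\us=d$ and $A^\vee\simeq A[-d]$, so \eqref{eq:coh} gives $\HH_d(A)\cong\HH^0(A)$. Finally, \eqref{eq:rep} and the invertibility of $\omega$ give
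\[
DC(A)\simeq\RHom_{\Ae}(A,\omega)\simeq\RHom_{\Ae}(A^\vee,A)\simeq C(A).
\]
Thus $\HH_{-d}(A)\cong D\HH_d(A)$.
\end{proof}

Each theorem rests on one proposition. In both cases we use that a morphism $X\to Y$ in $\mathcal D(\Fp G)$ is zero whenever $\sup X<\inf Y$.

\begin{prop}\label{prop:slope}
Let $f:M\to N$ be a morphism of perfect $A$-bimodules with $C(f)\ne0$. Then $\tau^-(M)\le\tau^+(N)$.
\end{prop}

\begin{proof}
Otherwise we can choose real numbers with $\tau^-(M)>\alpha>\beta>\tau^+(N)$. Apply Proposition \ref{prop:reduction}. For large $p$,
\[
\sup C^{(p)}(M_p)\le-\alpha p+b<-\beta p-b\le\inf C^{(p)}(N_p).
\]
Hence $C^{(p)}(f_p)=0$, which contradicts part (2) of that proposition.
\end{proof}

The second proposition says that a square-zero class of degree $0$ behaves, in its $p$-th power, like a class of degree $-1$. It comes from decomposing a cyclic tensor power by weight.

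\begin{prop}\label{prop:weight}
Let $B$ be a smooth and proper dg algebra over $\Fp$ with Serre bimodule $\omega_B$, and let $f:\omega_B\to\omega_B$ satisfy \eqref{eq:star}. Then $C^{(p)}(f)$ factors in $\mathcal D(\Fp G)$ through an object $Z$ with
\[
\sup Z\le\sup C^{(p)}(\omega_B)-(p-1).
\]
\end{prop}

\begin{proof}
Since $\omega_B$ is invertible, we have $f=z\otimes\id$ for a unique $z\in\HH^0(B)$, and $z^2=0$. Put $E=\Fp[x]/(x^2)$.

We first make $B$ an $E$-algebra. The complex $\RHom_{B^{\mathrm e}}(B,B)$ is the endomorphism object of the unit in the monoidal $\infty$-category of bimodules, so it is an $\mathbb E_2$-algebra. By \eqref{eq:star}, its connective cover is the ordinary commutative ring $\HH^0(B)$. Hence $x\mapsto z$ defines a map of $\mathbb E_2$-algebras $E\to\RHom_{B^{\mathrm e}}(B,B)$. Such a map is the same as an $E$-linear structure on the $\infty$-category of $B$-modules, and it makes the endomorphism algebra $B$ of the free module an $E$-algebra \cite[Section 4.8.5]{HA}. So we may replace $B$ by a quasi-isomorphic dg $E$-algebra for which multiplication by $x$ represents $z$. The left and right actions of $x$ on $\omega_B=\Hom_{\Fp}(B,\Fp)$ then agree, and they represent $f$.

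Consequently, multiplication is a morphism of pairs $(E\otimes B,E\otimes\omega_B)\to(B,\omega_B)$, with tensor products over $\Fp$. Composing the induced map with the shuffle map, we get a $G$-equivariant chain map
\[
\mu:C^{(p)}(E,E)\otimes C^{(p)}(B,\omega_B)\to C^{(p)}(B,\omega_B).
\]
The element $x^{\otimes p}\in E^{\otimes p}$ is a $G$-invariant $0$-cycle of $C^{(p)}(E,E)$. The map $\mu(x^{\otimes p}\otimes-)$ multiplies the coefficients $\omega_B^{\otimes p}$ by $x^{\otimes p}$, so it is $C^{(p)}(f)$.

Give $x$ weight $1$. The complex $C^{(p)}(E,E)$ is the $G$-equivariant direct sum of its weight components, and $x^{\otimes p}$ lies in the component $W$ of weight $p$. Thus $C^{(p)}(f)$ factors through $Z=W\otimes C^{(p)}(B,\omega_B)$. The equivalence \eqref{eq:underlying} preserves weights, so the homology of $W$ is the weight $p$ part of $\HH_*(E)$. The normalized Hochschild chains $E\otimes(\Fp x)^{\otimes i}$ of homological degree $i$ have weights $i$ and $i+1$. Hence $\sup W\le-(p-1)$, and the assertion follows.
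\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:range}}]
Suppose that $\Hh_j(A,M)\ne0$. By \eqref{eq:rep}, there are nonzero morphisms
\[
A^\vee\to M[-j]\qquad\text{and}\qquad M[-j]\to\omega .
\]
By Lemma \ref{lem:detect}, both remain nonzero after applying $C$. Proposition \ref{prop:slope} and \eqref{eq:inverse} now give
\[
-\us\le\tau^+(M)-j\qquad\text{and}\qquad \tau^-(M)-j\le\us .
\]
These are the two inequalities of the theorem.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:centre}}]
Since $\ls-\us>-1$, Corollary \ref{cor:bounds} shows that $\HH^j(A)=0$ for $j<0$.

The algebra $\HH^0(A)$ is commutative and finite dimensional. If it is not a product of fields, it contains an element $z\ne0$ with $z^2=0$. Then $f=z\otimes\id:\omega\to\omega$ is nonzero and satisfies \eqref{eq:star}, and $C(f)\ne0$ by Lemma \ref{lem:detect}. Choose $\alpha<\ls$ and $\beta>\us$ with $\beta-\alpha<1$, and apply Proposition \ref{prop:reduction}. By Proposition \ref{prop:weight}, the morphism $C^{(p)}(f_p)$ factors through an object $Z$ with
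\[
\sup Z\le-(\alpha+1)p+b+1 .
\]
Its target has no cohomology in degrees below $-\beta p-b$. Since $\alpha+1>\beta$, it is zero for large $p$. This contradicts Proposition \ref{prop:reduction}(2).
\end{proof}

\section{Examples}\label{sec:examples}

In this section $k=\mathbb C$.

\subsection{The case of residual categories}

Let $X$ be a smooth projective variety with a semiorthogonal decomposition $\mathcal D^b(X)=\langle\mathcal R,E_1,\dots,E_r\rangle$, where the $E_i$ are exceptional objects and $\mathcal R\neq0$. Then $\mathcal R\simeq\per A$ for a smooth and proper dg algebra $A$ \cite{Orl}. By the additivity of Hochschild homology and the theorem of Hochschild, Kostant and Rosenberg,
\[
\HH_j(A)\cong\bigoplus_{u-v=j}\Hh^v(X,\Omega_X^u)\qquad\text{for } j\ne0 .
\]
Corollaries \ref{cor:bounds} and \ref{cor:CY} therefore restrict the Hodge numbers of $X$.

\begin{prop}
We have $h^{u,v}(X)=0$ whenever $u\ne v$ and $|u-v|$ exceeds the upper Serre dimension of $\mathcal R$. If $\mathcal R$ is indecomposable and $\omega\simeq A[d]$ with $d\ge1$, then $\sum_{u-v=d}h^{u,v}(X)=1$.
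\end{prop}

So an indecomposable Calabi--Yau residual category always forces Hodge numbers of Calabi--Yau type. By Theorem \ref{thm:KP}, the bound on homology is attained for complete intersections with $e\mid\iota$. For a Calabi--Yau variety, where $\mathcal R=\mathcal D^b(X)$, all the bounds of Corollary \ref{cor:bounds} are attained.

\subsection{The case of a graded Kronecker quiver}

Let $A$ be the path algebra, with zero differential, of the quiver with two vertices and two parallel arrows of degrees $0$ and $w\ge2$. It is smooth and proper. Let $V$ be the graded space spanned by the arrows. The standard two-term resolution of $A$ gives
\[
\HH^*(A)\cong k\oplus\bigl(\End_k(V)/k\bigr)[-1].
\]
In particular $\HH^{1-w}(A)\ne0$. So negative Hochschild cohomology does occur, and Theorem \ref{thm:centre} needs a hypothesis on the Serre dimensions. Corollary \ref{cor:bounds} shows that $\us-\ls\ge w-1$ here.

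\subsection{The case of finite dimensional algebras}

Let $A$ be a ring-indecomposable finite dimensional algebra of finite global dimension. It is smooth and proper. It is called \emph{twisted fractionally Calabi--Yau} if $\omega^\ell\simeq A_\sigma[m]$ for an automorphism $\sigma$ and integers $\ell\ge1$ and $m$; in this case $\ls=\us=m/\ell$. Every ring-indecomposable $d$-representation-finite algebra has this property \cite{HI}. If $A$ is $d$-representation-infinite \cite{HIO}, then $(A^\vee)^n$ is concentrated in degree $nd$, so $\ls=\us=d$.

\begin{prop}
If $A$ is twisted fractionally Calabi--Yau or $d$-representation-infinite, then its centre is $k$. In the first case we also have $\HH^j(A)=0$ for $j>2m/\ell$.
\end{prop}

\begin{proof}
The centre $\HH^0(A)$ is a local algebra. Apply Theorem \ref{thm:centre} and Corollary \ref{cor:bounds}.
\end{proof}

The last bound is attained by the canonical algebras of type $(2,2,2,2)$, for which $m/\ell=1$ and $\HH^2(A)\ne0$ \cite{Hap}.

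Finally, smoothness cannot be omitted. For a Frobenius algebra we have $\omega\cong A_\nu$, so the limits defining $\ls$ and $\us$ are both $0$. However, $k[x]/(x^2)$ has a nonreduced centre and nonzero Hochschild homology and cohomology in every degree $j\ge0$. The Nakayama algebras computed in \cite[Section 5]{ISU} also have nonzero Hochschild cohomology in infinitely many degrees.

\end{document}
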